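\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\I}{\mathrm I}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Op}{O_\prec}
\setlist{noitemsep,topsep=4pt}

\title{Central limit theorem for critical vector-valued $\Phi^4$ equations\\ in dimensions five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $N$-component stochastic Allen--Cahn, or dynamical $\Phi^4$, equation on $\R^d$, $d\ge5$, driven by a noise of small fixed amplitude that is white in time and smooth in space. We prove that the mass can be tuned so that the equation has a unique stationary solution which converges, under diffusive rescaling, to the massless additive stochastic heat equation. At this critical mass all solutions synchronize at the optimal rate $t^{-1/2}$, and slowly varying data follow a deterministic Allen--Cahn system with renormalized coefficients. The invariant measure is not explicit, the flow need not preserve an order, and the non-linearity need not be a gradient. The proof is an induction on scales built on the supremum of the linearized flow over all initial conditions.
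\end{abstract}

\section{Introduction}

This article is concerned with the large scales of the system
\begin{equation}\label{eq:main}
\partial_tu=\Delta u+\nu u-f(u)+\beta\,\rho*\xi,\qquad u(t,x)\in\R^N,\quad x\in\R^d,
\end{equation}
in dimension $d\ge5$. Here $\xi$ is an $\R^N$-valued space-time white noise, and the convolution is in space, with a smooth, radial, compactly supported $\rho\ge0$ of integral one. The non-linearity is cubic. The main example is $f(u)=|u|^2u$, which gives the dynamical $\Phi^4_d$ model with $O(N)$ symmetry. Dividing $u$ by $\beta$ turns weak noise into a weak coupling $\beta^2$. The rescaled field
\begin{equation}\label{eq:rescaled}
u_\eps(t,x)=\eps^{1-d/2}u(\eps^{-2}t,\eps^{-1}x)
\end{equation}
solves an equation with mass $\eps^{-2}\nu$ and non-linearity $\eps^{d-4}f$. The equation is thus supercritical in the sense of singular SPDEs. The theory of dynamic critical phenomena \cite{HH} predicts that, at a critical value of $\nu$, the field $u_\eps$ becomes the solution of a linear stochastic heat equation. This is expected to persist without detailed balance \cite{GJH}.

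Our starting point is the work of Piernot and Ying \cite{PY}. They prove a central limit theorem for the scalar equation with $\nu=\beta=0$ and random initial data in $d\ge3$, following the two-dimensional results \cite{GRZ,CD}. As in \cite{CD}, the maximum principle bounds the Malliavin derivative by the heat kernel. They ask whether one can go beyond the maximum principle, and they single out the $\Phi^4$ equation with additive noise in $d\ge5$ as a much harder problem. The obstacle is the counterterm $\nu$, because of which the same bound grows exponentially in time.

Much is known about the equilibrium lattice model. Gaussianity of its scaling limits for $d\ge5$ goes back to Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro}, and for $d=4$ it is due to Aizenman and Duminil-Copin \cite{ADC}. The critical two-point function is studied in \cite{Sak,BHH,DCP}. These works use correlation inequalities and concern one or two components. The renormalization group treats weak coupling \cite{GK}, for any number of components \cite{BBS}. For the dynamics, Bauerschmidt and Dagallier \cite{BD} prove a log-Sobolev inequality throughout the high temperature phase of the scalar model, with a constant that is far from sharp near the critical point. All these methods start from the Gibbs measure. Equation \eqref{eq:main} has no such explicit invariant measure, even when $f$ is a gradient, because the noise is mollified.

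Gaussian limits have been obtained for other supercritical SPDEs by means of the Cole--Hopf transform \cite{MU,DGRZ}, a martingale structure \cite{GL}, or a Gaussian invariant measure \cite{CGT}. None of these is available for \eqref{eq:main}.

\subsection{Main results}

We assume that $f:\R^N\to\R^N$ is a homogeneous cubic polynomial with two properties.
\begin{enumerate}[label=(F\arabic*)]
\item $v\cdot Df(u)v>0$ for all $u,v\neq0$.
\item The only matrices that commute with the group $\Gamma=\{O\in O(N):f\circ O=O\circ f\}$ are the multiples of the identity.
\end{enumerate}
Both hold for $|u|^2u$ and every $N\ge1$. They also hold for the system of Busse--Heikes type $f_i(u)=|u|^2u_i+c\,u_i(u_{i+1}^2-u_{i+2}^2)$, $i\in\mathbb Z/3\mathbb Z$, with small $c\ne0$, which is not a gradient. Initial data and solutions are always continuous and of polynomial growth in $x$, locally uniformly in time.

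\begin{theorem}\label{thm:main}
Let $d\ge5$ and $N\ge1$, and let $f$ satisfy (F1) and (F2). For every sufficiently small $\beta>0$ there exist $\nu_c\in\R$ and $a,\sigma>0$ with the following properties. For $\nu=\nu_c$, equation \eqref{eq:main} has almost surely a unique solution $u$ defined for all $t\in\R$. It is stationary in space and time. As $\eps\downarrow0$, the field $u_\eps$ converges in law in $C(\R,\mathcal S'(\R^d)^N)$ to the centered stationary solution
\[
X(t)=\sigma\int_{-\infty}^te^{a(t-s)\Delta}\tilde\xi(\mathrm ds)\qquad\text{of}\qquad\partial_tX=a\Delta X+\sigma\tilde\xi ,
\]
where $\tilde\xi$ is a space-time white noise. In addition, writing $u^\phi$ for the solution with $u^\phi(0)=\phi$:
\begin{enumerate}[label=(\roman*)]
\item For all $t>0$ and $x\in\R^d$, we have $\E\sup_\phi|u^\phi(t,x)-u(t,x)|^2\le C/t$.
\item There exist $z>0$ and a homogeneous cubic $\bar f$ satisfying (F1) such that, for bounded Lipschitz $\phi$ and $t>0$,
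\[
\eps^{-1}u^{\eps\phi(\eps\,\cdot)}(\eps^{-2}t,\eps^{-1}\,\cdot)\longrightarrow U(t),\qquad\partial_tU=a\Delta U-\bar f(U),\quad U(0)=z\phi,
\]
in probability against every test function in $C_c^\infty(\R^d)$.
\end{enumerate}
\end{theorem}

The amplitude $\beta$ is fixed as $\eps\downarrow0$. Item (ii) shows that the rate in (i) is optimal. It also shows that the non-linearity, which disappears from the fluctuations, still governs the relaxation to stationarity.

\begin{remark}
Assumption (F2) ensures that a single scalar counterterm suffices and that $a$ is a scalar. We do not treat large $\beta$ or $d=4$, and we do not prove that $\nu_c$ is unique.
\end{remark}

\subsection{Notations and conventions}

We write $p_t$ for the kernel of $e^{t\Delta}$, $e_k(x)=e^{ik\cdot x}$, and $\I$ for the identity matrix. We use $|\cdot|$ for the Euclidean or operator norm and $\|\cdot\|_p$ for the norm of $L^p(\P)$. The symbol $\|\cdot\|$ denotes the supremum norm in space and the associated norm of multilinear maps.

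The solution at time $t$ started from $\phi$ at time $s$ is $S_{t,s}\phi$. Derivatives with respect to $\phi$ are denoted by $D^nS_{t,s}(\phi)$, and the Malliavin derivative by $\mathcal D$. Along a given solution $u$ we put $J_{t,s}=DS_{t,s}(u_s)$. The reference solution is $u^*_t=S_{t,0}0$, and $J^*$ is its linearized flow. We always have $|\nu|\le1$.

A \emph{scale} is a power of two. Powers of a scale that serve as durations are rounded down to a power of two. The proof uses parameters
\[
\gamma\gg\alpha\gg\kappa\gg1/q\gg1/M\gg1/p\gg\delta\gg\theta\gg1/T_0\gg\beta,
\]
each taken small enough in terms of $d,N,f,\rho$ and of those on its left, with $T_0$ a scale. Constants do not depend on $\beta$ or $\nu$, and before Section~\ref{sec:proof} they do not depend on $T_0$. At scale $T$ we put $\Lambda=T^\kappa$. We write $X\prec Y$, or $X=\Op(Y)$, if $\|X\|\le\Lambda^CY$ with $C$ depending only on $d$. A quantity is \emph{negligible} if it is $O(T^{-n})$ for every $n$.

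\section{Outline of the proof}

\subsection{Heuristics behind the Gaussian limit}

The Malliavin derivative of the solution is $\mathcal D_{s,y}u_t=\beta J_{t,s}\rho_y$, where $\rho_y=\rho(\cdot-y)\I$ and $J$ is the propagator of $\partial_t-\Delta-\nu+Df(u)$. We shall show that, when $\nu$ compensates the random potential $Df(u)$,
\[
J_{t,s}\rho_y(x)\approx\psi_t(x)\,p_{a(t-s)}(x-y)\,m(s,y)
\]
for two stationary matrix fields $\psi$ and $m$. By the Clark--Ocone formula, large scale averages of $u$ are then stochastic integrals whose brackets obey an ergodic theorem. This gives Gaussianity.

The dimension enters as follows. A unit change of the noise, made a time $\tau$ ago, changes $u$ by $\tau^{-d/2}$ on a ball of radius $\sqrt\tau$. Suppose that the second derivative of the flow has size $\sqrt\tau$, as it does for the equation without noise and mass. Then solutions of the linearized equation change by $\tau^{1/2-d/2}$ on that ball. By the Poincar\'e inequality, their averages on length scale $R$ have variance of order $\int_{R^2}^\infty\tau^{1-d/2}\dd\tau$, which is small exactly when $d>4$.

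\subsection{Large fields}

This argument assumes bounds on the derivatives of the flow, and it loses moments at each use of H\"older's inequality. Moreover, $J$ may grow exponentially in rare regions. The main difficulty is to recover these losses from one scale to the next.

To do so, we prove every estimate \emph{uniformly over the initial condition}. An estimate on a time interval then depends only on the noise in that interval, and disjoint intervals are independent. As a result, a bound that holds with probability $1/2$ holds, up to powers of $\Lambda$, with overwhelming probability. In the same way, a first moment close to one yields high moments.

The price is that we must follow solutions that are far from stationarity. We show that they all obey an effective equation $\partial_tW=a\Delta W-\bar f(W)$, where $\bar f$ is close to $f$. This equation comes down from infinity, and its linearization is dominated by the heat kernel. These two facts restore the uniform estimates at the next scale.

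\subsection{Main tools}

By (F1), we have $(f(u)-f(v))\cdot(u-v)\ge c|u-v|^4$. Kato's inequality therefore gives, for all initial data (see Appendix~\ref{app}),
\begin{gather}
|J_{t,s}(x,y)|\le e^{\nu(t-s)}p_{t-s}(x-y),\label{eq:kato}\\
\|S_{t,s}\phi-S_{t,s}\phi'\|\le C\big((t-s)^{-1}+|\nu|\big)^{1/2}.\label{eq:down}
\end{gather}
These bounds are sharp only for times up to $1/|\nu|$. Higher derivatives are given by Duhamel's formula. For instance,
\begin{equation}\label{eq:tree}
D^2S_{t,s}[g,g']=-\int_s^tJ_{t,r}\,D^2f(u_r)[J_{r,s}g,J_{r,s}g']\dd r .
\end{equation}
In general $D^nS$ is a finite sum of trees with edges $J$ and vertices $D^2f(u)$ or $D^3f$.

Several ideas are borrowed. The induction is in the spirit of \cite{BK,SZ} on diffusions in random environments, and its combination with Gaussian concentration comes from quantitative homogenization \cite{GO}. The stopping argument in Lemma~\ref{lem:JN} is of John--Nirenberg type and is close to one used by Junk \cite{Junk} for directed polymers. Estimates uniform in the initial condition were used for subcritical $\Phi^4$ equations in \cite{MW,GT}. The choice of $\nu_c$ by nested intervals is that of Bleher and Sinai \cite{BS}. For the use of the Clark--Ocone formula, see \cite{GL}.

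\section{Preliminaries}

\subsection{The Malliavin calculus setting}

Let $\mathcal F_s$ be generated by the noise up to time $s$. For $n\ge2$ and $Y\in\mathbb D^{1,n}$ we use the Poincar\'e inequality and the Clark--Ocone formula \cite{Nua}:
\begin{equation}\label{eq:malliavin}
\|Y-\E Y\|_n\le C_n\Big\|\iint|\mathcal D_{s,y}Y|^2\dd y\dd s\Big\|_{n/2}^{1/2},\qquad
Y-\E Y=\iint\E[\mathcal D_{s,y}Y\mid\mathcal F_s]\,\xi(\mathrm ds\,\mathrm dy).
\end{equation}
Since the noise is additive, $\mathcal D_{s,y}$ acts by differentiating with respect to the state at time $s$ in the direction $\beta\rho_y$.

\subsection{The maximal response kernel}

Define
\[
K_{t,s}(x,y)=\sup_\phi|DS_{t,s}(\phi)(x,y)|.
\]
This kernel is stationary, depends only on the noise in $[s,t]$, and obeys \eqref{eq:kato}. By the chain rule,
\begin{equation}\label{eq:submult}
K_{t,s}\le K_{t,r}K_{r,s},\qquad s<r<t,
\end{equation}
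where the product is the composition of kernels. Put $\omega_T(x)=e^{\theta|x|/\sqrt T}$ and
\[
k_T=\max_{t\in\{0,\dots,T\}}\int K_{0,-t}(0,y)\omega_T(y)\dd y,\qquad
k'_T=\max_{t\in\{0,\dots,T\}}\int K_{t,0}(x,0)\omega_T(x)\dd x .
\]
For $t=0$ both integrals are understood to equal $1$.

\begin{lemma}\label{lem:JN}
For every $p\ge1$ there exist $\delta,C>0$, depending only on $p$ and $d$, such that $\E k_T\le1+\delta$ implies $\|k_T\|_p\le C$. The same holds for $k_T'$.
\end{lemma}

\begin{proof}
Let $Y_t$ be the integral in the definition of $k_T$. By \eqref{eq:kato} and \eqref{eq:submult}, $Y_{t+1}\le bY_t$ with $b=e\int p_1(y)e^{|y|}\dd y$. Fix $A\ge1$ and let $\tau$ be the first integer with $Y_\tau>A$, so that $Y_\tau\le bA$. On $\{\tau=t\le T\}$ we have
\[
k_T\le\int K_{0,-t}(0,y)\,\omega_T(y)\,\tilde k(y)\dd y,
\]
where $\tilde k(y)$ is the copy of $k_T$ based at $(-t,y)$. This copy is independent of the noise in $[-t,0]$, which determines both the event and the kernel. Hence $k_T-Y_\tau\ge0$ has conditional expectation at most $\delta Y_\tau$. Markov's inequality gives
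\[
\P(k_T>2bA)\le\delta\,\P(k_T>A).
\]
It remains to iterate this bound with $\delta=(4b)^{-p}$. For $k_T'$ the same argument runs forward in time.
\end{proof}

\section{The induction on scales}\label{sec:induction}

\subsection{The induction hypothesis}

By (F2) and spatial symmetry, there are real numbers $R_t(k)$ such that $\E J^*_{t,0}[e_k\I]=R_t(k)e_k\I$. Put $z_t=R_t(0)$. The effective mass, diffusivity and non-linearity at scale $T$ are
\[
\mu_T=\log\frac{z_T}{z_{T/2}},\qquad a_T=-\log\frac{R_T(k)}{z_T}\ \ (|k|=T^{-1/2}),\qquad f_T(v)=-\frac{\E D^3S_{T,0}(0)[v,v,v]}{6Tz_T^3},
\]
where $v\in\R^N$ is viewed as a constant function. We also set
\[
\psi^T_t=z_{\sqrt T}^{-1}\,DS_{t,t-\sqrt T}(0)[\I],\qquad Q_Tg=p_{T^{1-8\gamma}}*g .
\]
The matrix field $\psi^T$ is stationary and has mean $\I$. Fix a closed ball $\mathcal U$ of homogeneous cubic maps, centered at $f$, such that (F1) holds on the closed ball of twice the radius. Consider the following conditions at scale $T$.
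\begin{enumerate}[label=(H\arabic*)]
\item $\E k_T\le1+\delta$ and $\E k'_T\le1+\delta$.
\item $z_t\in[\frac12,2]$ for $t\le T$, $a_T\in[\frac12,2]$, and $f_T\in\mathcal U$.
\item For the equation on the torus of side $T^3$, outside an event of probability $T^{-M}$, all data $\phi,\phi'$ satisfy
\begin{align}
K_{T,0}&\le T^{-d/2+\kappa},& \|S_{T,0}\phi-S_{T,0}\phi'\|&\le T^{-1/2+\kappa},\label{eq:H3a}\\
\max_{t\in\{0,\dots,T\}}\|D^2S_{t,0}(\phi)\|&\le T^{1/2+\kappa},&\|(1-\psi^T_TQ_T)DS_{T,0}(\phi)\|&\le T^{-\gamma}.\label{eq:H3b}
\end{align}
\end{enumerate}
The last bound says that a linearized solution is determined by its local averages. We say that $\mathcal H(T)$ holds if (H1) and (H2) hold at all scales up to $T$, (H3) holds at all scales in $[T_0^\kappa,T]$, and $|\mu_{T'}|\le T'^{-1/100}$ at all scales $T'\in[T_0,T]$.

\begin{proposition}\label{prop:induction}
For small $\beta$ there exists $\nu_c$, with $|\nu_c|T_0\le3T_0^{-1/100}$, for which $\mathcal H(T)$ holds at every scale $T\ge T_0$.
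\end{proposition}

In Subsections~\ref{sec:apriori} to~\ref{sec:effective} we fix a scale $T>T_0$ and assume $\mathcal H(T/2)$. We work on the torus of side $T^3$ during $[0,T]$, and abbreviate $\psi=\psi^T$ and $Q=Q_T$. By Lemma~\ref{lem:local}, expectations on this torus differ negligibly from those on $\R^d$.

\subsection{A priori bounds}\label{sec:apriori}

Let $\ell\in[\Lambda,T/2]$ be a scale. An interval $[s,s+\ell]$ with integer $s$ is a \emph{good slab} if the four bounds of (H3) at scale $\ell$, shifted by $s$ and with doubled right hand sides, hold on our torus of side $T^3$. This event depends only on the noise in the slab. To estimate its probability, compare each unit cube with a torus of side $\ell^3$ around it by Lemma~\ref{lem:local}. The probability is then at least $1-CT^{3d}\ell^{-M}\ge1/2$.

\begin{lemma}\label{lem:apriori}
Outside an event of probability $T^{-\kappa p/20}$, the following hold for all initial data and all $0\le s<t\le T$, with $\tau=1+t-s$.
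\begin{enumerate}[label=(\alph*)]
\item The integrals of $K_{t,s}(x,y)e^{\theta|x-y|/\sqrt{2\tau}}$ in $x$ and in $y$ are at most $\Lambda^{1/10}$.
\item If $t-s\ge1$, then $K_{t,s}\prec\tau^{-d/2}$ and $S_{t,s}\phi-S_{t,s}\phi'\prec\tau^{-1/2}$.
\item $D^nS_{t,s}\prec\tau^{(n-1)/2}$ for $1\le n\le4$. Moreover, $D^nS_{t,s}[g_1,\dots,g_n](x)$ is negligible if $\|g_i\|\le1$ and one of the $g_i$ vanishes within distance $\Lambda\sqrt\tau$ of $x$.
\item For each scale $\ell\in[\Lambda,T/2]$, any $\lceil\Lambda\rceil$ consecutive slabs of length $\ell$ include a good one.
\end{enumerate}
\end{lemma}

\begin{proof}
For integer times and a fixed base point, the integrals in (a) are bounded in $L^p(\P)$ by (H1) and Lemma~\ref{lem:JN}. If $t-s>T/2$, we first split the interval into two independent parts using \eqref{eq:submult}. Applying \eqref{eq:kato} during the first and last one to two units of time, we may insert a supremum over a unit cube of base points and over unit intervals of times. Markov's inequality and a union bound give (a).

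By Lemma~\ref{lem:wp} we may also assume that $\|S_{t,s}0\|\le\Lambda$ for integer $s$ and $t\le s+3$. By \eqref{eq:down}, every solution started at time $s$ then obeys $u_t\prec1+(t-s)^{-1/2}$. The tree formula and (a) now give $D^nS_{t,s}\prec\tau^C$. They also give the second claim in (c), since some edge between the root and the leaf $g_i$ has length at least $\Lambda\sqrt\tau/n$. This settles (c) for $\tau\le\Lambda^3$. In that range (b) follows from (a), \eqref{eq:kato} and \eqref{eq:down}.

Item (d) fails with negligible probability, by independence. If $\tau>\Lambda^3$, then $[s,t]$ contains a good slab of length at least $\tau/(8\Lambda)$. Using \eqref{eq:H3a} on that slab, and (a) before and after it, gives (b).

For $n=2$, take a scale $\ell\in[\Lambda,T/2]$ and an integer $s$. Starting from $s$, wait for the first integer time $t$ at which $\sup_\phi\|D^2S_{t,s}(\phi)\|>2\ell^{1/2+\kappa}$, and then restart. The successive waiting times are independent, and each exceeds $\ell$ with probability at least $1/2$. Outside a negligible event there are therefore at most $\Lambda$ restarts in $[s,s+\ell]$. We apply the chain rule, with the short time bound on the unit interval before each restart and with (a) for the first derivatives. This gives $D^2S_{t,s}\prec\ell^{1/2}$ for $t\le s+\ell$, and (c) for $n=2$ follows.

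For $n=3,4$, bisect $[s,t]$ repeatedly until the pieces have length at most one, and expand by the chain rule. Then $D^nS_{t,s}$ is a sum of terms $JV_I[J\cdot,\dots,J\cdot]$, one for each interval $I$ produced. For a final interval, $V_I$ is the $n$-th derivative of the flow on $I$. For a bisected interval, $V_I$ involves only derivatives of order less than $n$ on its two halves. By induction on $n$, $V_I\prec|I|^{(n-1)/2}$. The sum of these bounds is $\prec\tau^{(n-1)/2}$.
\end{proof}

By the tree formula and H\"older's inequality, the fields considered below and their Malliavin derivatives are bounded by $T^C$ in $L^{p/C}(\P)$. The exceptional event of Lemma~\ref{lem:apriori} can thus be ignored in $L^{\sqrt p}(\P)$. Likewise, events of probability $T^{-M/2}$ can be ignored in $L^q(\P)$.

\subsection{The response to plane waves}

From now on, times belong to a fixed set $(\mathbb Z+F)\cap[0,T]$, where $F$ contains $0$ and has at most $T$ elements. The estimates are uniform in $F$, so any prescribed real times can be included. Put $B=T^{199/200}$.

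Let $n\in\{1,2,3\}$, let $v_i$ be basis vectors of $\R^N$, and let $k_i$ be frequencies of the torus with $|k_i|\le T^{-1/3}$. A \emph{test field} is any of the following:
\begin{align*}
\text{(I)}\quad j(t)&=T^{(1-n)/2}\,D^nS_{t,s}(0)[e_{k_1}v_1,\dots,e_{k_n}v_n],&&t\ge s,\\
\text{(II)}\quad j(t)&=T^{(1-n)/2}\,D^nS_{t,s}(u^*_s)[\psi_se_{k_1}v_1,\dots,\psi_se_{k_n}v_n],&&t\ge s\ge\sqrt T,\\
\text{(III)}\quad j(t)&=B^{1/2}(u^*_t-S_{t,s}0),&&t\ge s+B/2 .
\end{align*}
By Lemma~\ref{lem:apriori}, $j(t)\prec1$. The symmetry $\xi\mapsto-\xi$ gives $\E j(t)=0$ for $n=2$ and for type (III). In the other cases $\E j(t)$ is a plane wave of frequency $\sum k_i$, by stationarity.

\begin{proposition}\label{prop:plane}
Let $\eta=T^{-1/33}$. Outside an event of probability $T^{-2M}$, the conclusions of Lemma~\ref{lem:apriori} hold, and every test field defined on $[t-\sqrt T,t]$ satisfies
\begin{equation}\label{eq:plane}
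j(t)=\psi_t\,\E j(t)+\Op(\eta).
\end{equation}
Moreover, $p_\tau*\psi_t=\I+\Op(\eta)$ for all $\tau\ge T^{1/8}$ and $t\ge\sqrt T$.
\end{proposition}

\begin{proof}
\emph{Step 1: localized perturbations.} Call $g$ a \emph{bump at $y$ of age $\tau\ge1$ and mass $A$} if $g\prec A\tau^{-d/2}$, and $g$ is negligible outside a ball around $y$ of radius $\Op(\sqrt\tau)$. Let $g_0$ be a bump of age $\tau_0$ and mass $1$, and let $g_1,\dots,g_l\prec1$, where $l\le3$. We claim that
\begin{equation}\label{eq:bump}
D^{l+1}S_{r+\tau,r}[g_0,\dots,g_l]\ \text{ is a bump of age $\tau_0+\tau$ and mass $(1+\tau)^{l/2}$.}
\end{equation}
For $l=0$ this follows from Lemma~\ref{lem:apriori}(a,b). For $l\ge1$, cut the time interval at the points $r_i=r+\min((2^i-1)\tau_0,\tau)$. By the chain rule, the field in \eqref{eq:bump} equals $\sum_iJ_{r+\tau,r_{i+1}}V_i$. Here $V_i$ consists of derivatives of $S_{r_{i+1},r_i}$ of order at least two, applied to derivatives of $S_{r_i,r}$ of order at most $l$. In each term one argument contains $g_0$, and by induction it is a bump of age comparable to $2^i\tau_0$. By Lemma~\ref{lem:apriori}(c), $V_i$ is a bump of comparable age and of mass $(1+\tau)^{l/2}$. There are $O(\log T)$ terms, so the case $l=0$ gives \eqref{eq:bump}.

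\emph{Step 2: concentration.} For a test field $j$ and $r<t$, we claim that $\mathcal D_{r,y}j(t)$ is a bump at $y$ of age $\tau=1+t-r$ and mass $\sqrt\tau$.

For types (I) and (II) with $r>s$, it is a sum of terms $\beta T^{(1-l)/2}D^{l+1}S_{t,r}[\rho_y,g_1,\dots,g_l]$ with $1\le l\le n$ and $g_i\prec1$, and \eqref{eq:bump} applies. For type (II) with $r<s$, the derivative falls on $u^*_s$ or on $\psi_s$. It produces a bump of age $1+s-r$ and mass $1$ or $\sqrt{1+s-r}$, respectively, and we apply \eqref{eq:bump} once more. For type (III), each solution has a derivative of mass $1$. This suffices when $r<s+B/4$, since then $\tau\ge B/4$. For larger $r$, the two solutions differ by $\Op(B^{-1/2})$ at time $r$, and we use \eqref{eq:bump} with $l=1$ along the segment joining them.

Put $\ell=T^{1/8}$, and let $R^2=\ell^{1-8\gamma}$, so that $Q_\ell$ is the convolution with $p_{R^2}$. The claim yields
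\[
\iint|\mathcal D_{r,y}Q_\ell j(t,x)|^2\dd y\dd r\prec\int_1^\infty\tau\,(R^2+\tau)^{-d/2}\dd\tau\le CR^{4-d}\le\eta^2 .
\]
Here we used $d\ge5$. We apply \eqref{eq:malliavin} with exponent $\sqrt p$. Then we take a union bound over the polynomially many test fields and times, and over a spatial net of mesh $1/T$. With the required probability,
\begin{equation}\label{eq:conc}
Q_\ell j(t)=\E j(t)+\Op(\eta)\quad\text{for all test fields and times.}
\end{equation}
In particular $Q_\ell\psi_t=\I+\Op(\eta)$, which gives the last assertion.

\emph{Step 3: from averages to the field.} Let $t_0=t-\sqrt T$, and let $\tilde J$ be the linearized flow along $S_{\cdot,t_0}0$. For $r$ in the window $[t-T^{1/4},t]$, put
\[
\chi_r=z_{r-t_0}^{-1}\tilde J_{r,t_0}\I,\qquad W_r=\E j(r),\qquad g_r=j(r)-\chi_rW_r .
\]
Since $\chi_t=\psi_t$, we must show that $g_t\prec\eta$. We have $\nabla W_r\prec T^{-1/3}$, so \eqref{eq:conc} gives $Q_\ell\chi_r=\I+\Op(\eta)$ and $Q_\ell g_r\prec\eta$.

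Let $r<r'$ lie in the window. There, all solutions started no later than $t_0$ agree up to $\Op(T^{-1/4})$. Lemma~\ref{lem:apriori}(c) therefore gives $j(r')=\tilde J_{r',r}j(r)+\Op(T^{-1/8})$. Since $W_r$ is almost constant over the range of $\tilde J_{r',r}$, we also have $\tilde J_{r',r}[\chi_rW_r]=c\chi_{r'}W_r+\Op(\eta)$, with $c=z_{r'-t_0}/z_{r-t_0}$. Hence
\[
\tilde J_{r',r}g_r=g_{r'}+\chi_{r'}(W_{r'}-cW_r)+\Op(\eta).
\]
Up to $\Op(\eta)$, the operator $1-\chi_{r'}Q_\ell$ fixes the first term on the right and annihilates the second. Thus
\begin{equation}\label{eq:contract}
g_{r'}=(1-\chi_{r'}Q_\ell)\tilde J_{r',r}g_r+\Op(\eta).
\end{equation}
Suppose that $r'$ is the end of a good slab of length $\ell$ contained in $[r,r']$. Then \eqref{eq:H3b} gives $(1-\psi^\ell_{r'}Q_\ell)\tilde J_{r',r}\prec\ell^{-\gamma}$. Applying this operator to $\chi_r$ shows that $\chi_{r'}-\psi^\ell_{r'}\prec\ell^{-\gamma}$. So \eqref{eq:contract} implies $\|g_{r'}\|\le\frac12\|g_r\|+\Op(\eta)$. The window contains more than $\Lambda$ disjoint good slabs. We iterate over them and use \eqref{eq:contract} a last time with $r'=t$.
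\end{proof}

\subsection{The flow of the coefficients}

Let $c_0=1/2000$. As before, symmetry gives real numbers $\lambda_{t,s}(k)$ such that
\[
\E J^*_{t,s}[\psi_se_k]=\lambda_{t,s}(k)e_k\I .
\]

\begin{proposition}\label{prop:coeff}
For $2B\le t\le T$,
\begin{equation}\label{eq:flow}
|\mu_T-2\mu_{T/2}|\le T^{-1/70},\qquad|z_t-z_{T/2}|+|a_T-a_{T/2}|+|f_T-f_{T/2}|\le T^{-c_0}.
\end{equation}
If $s\ge B$, $t\ge s+B$ and $|k|\le T^{-1/2+c_0}$, then
\begin{equation}\label{eq:gauss}
\lambda_{t,s}(k)=e^{-a_T(t-s)|k|^2}+O(T^{-c_0}).
\end{equation}
If in addition $t-s$ is a multiple of $B$ and $|v|\le1$, then
\begin{equation}\label{eq:cubic}
\tfrac16\E D^3S_{t,s}(u^*_s)[\psi_sv,\psi_sv,\psi_sv]=-(t-s)f_T(v)+O(T^{1-c_0}).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Homogeneity in time.} By \eqref{eq:plane} for type (III), $\|u^*_s-S_{s,s-B}0\|\le T^{-1/2-1/40}$ for $s\ge B$. Replacing one of these two data by the other changes $D^nS_{t,s}$ by $\Op(T^{(n-1)/2-1/40})$, for $n\le3$. Up to $\Op(T^{-1/40})$, the mean of a test field of type (II) with $s\ge B$ thus depends on $(s,t)$ only through $t-s$. Write $\lambda_\tau=\lambda_{B+\tau,B}$. Applying $J^*$ to \eqref{eq:plane} and taking expectations gives
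\begin{equation}\label{eq:mult}
\lambda_{\tau+\tau'}=\lambda_\tau\lambda_{\tau'}+\Op(T^{-1/40}),\qquad R_{B+\tau}=\lambda_\tau R_B+\Op(T^{-1/40}),
\end{equation}
for $\tau,\tau'\ge B$, as long as the total time is at most $T$.

Let $\tau\in[B,2B]$. Iterating at most $T/B$ times gives $|\lambda_{n\tau}-\lambda_\tau^n|\le T^{-1/55}\max(1,|\lambda_\tau|^n)$. Since $\lambda_{n\tau}\prec1$, we deduce that
\begin{equation}\label{eq:power}
\lambda_\tau^n\prec1,\qquad\lambda_{n\tau}=\lambda_\tau^n+O(T^{-1/60}),\qquad R_{B+n\tau}=\lambda^n_\tau R_B+O(T^{-1/60}).
\end{equation}

\emph{Mass.} Take $k=0$ in the last formula, first with $n=1$ and then with $n\tau$ close to $T/4$. By (H2), $\lambda_\tau(0)=1+O(B/T)$. Write $\lambda_B(0)=e^{bB}$. Since $T/4$ is a multiple of $B$, we get $\mu_{T/2}=bT/4+O(T^{-1/60})$ and $\mu_T=bT/2+O(T^{-1/60})$. This proves the first bound in \eqref{eq:flow}. By $\mathcal H(T/2)$, it also gives $|b|T\le CT^{-1/100}$.

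\emph{Diffusivity.} The functions $\lambda_\tau$ and $R_B$ are Fourier transforms of kernels with the symmetries of the cube. By Lemma~\ref{lem:apriori}(a), the absolute moments of order $l\le4$ of these kernels are $\Op(B^{l/2})$. For $|k|\le T^{-1/2+c_0}$, Taylor's formula gives
\[
\lambda_\tau(k)=1+O(T^{-1/400}),\qquad R_B(k)=z_B+O(T^{-1/400}),
\]
and $\log\lambda_B(k)=bB-\tilde aB|k|^2+\Op(B^2|k|^4)$ for some $\tilde a\prec1$. Note that $TB|k|^4\le T^{-3/1000}$. We insert these expansions in \eqref{eq:power}, and use \eqref{eq:mult} for one last block of length between $B$ and $2B$. For all $\tau\ge B$ and $t\ge2B$ we obtain
\[
\lambda_\tau(k)=e^{-\tilde a\tau|k|^2}+\Op(T^{-1/400}),\qquad R_t(k)=z_Be^{-\tilde at|k|^2}+\Op(T^{-1/400}).
\]
Hence $z_t-z_B$, $a_{T/2}-\tilde a$ and $a_T-\tilde a$ are $\Op(T^{-1/400})$. Here we moved the frequencies defining $a_{T/2}$ and $a_T$ by $O(T^{-3})$ so that they fit the torus. This proves \eqref{eq:gauss}.

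\emph{Non-linearity.} Let $c(t)$ be $-\frac16\E D^3S_{t,s}(u^*_s)[g,g,g]$, where either $s\ge B$ and $g=\psi_sv$, or $s=0$ and $g=v$. Put $\zeta=1$ in the first case and $\zeta=z_B$ in the second. Let $B\tilde f(v)$ be the value of $c(2B)$ when $s=B$, so that $\tilde f\prec1$.

Let $t-s$ be a positive multiple of $B$. By \eqref{eq:plane}, the first three derivatives of $S_{t,s}$ in the direction $g$ are
\[
\zeta\psi_tv+\Op(T^{-1/100}),\qquad O(T^{1/2-1/40}),\qquad-6\psi_tc(t)+O(T^{1-1/40}).
\]
The chain rule on $[t,t+B]$ and homogeneity in time then give
\[
c(t+B)=e^{bB}c(t)+\zeta^3B\tilde f(v)+\Op(BT^{-1/100}).
\]
As $c(s+B)\prec B$, summation yields $c(t)=\zeta^3(t-s)\tilde f(v)+\Op(B)$. The second case shows that $f_T$ and $f_{T/2}$ both equal $\tilde f+\Op(T^{-1/400})$. The first case then gives \eqref{eq:cubic}.
\end{proof}

\subsection{The effective equation}\label{sec:effective}

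We work on the event of Proposition~\ref{prop:plane}. Put $G_t=e^{ta_T\Delta}$ and $\tau_0=T^{1-4\gamma}$. Call $W$ \emph{slow} if $W=p_{T^{1-14\gamma}}*g$ for some $g\prec1$. We shall often use that, by Proposition~\ref{prop:plane},
\begin{equation}\label{eq:average}
p_\tau*(\psi_tW)=W+\Op\big(\eta\|W\|+\sqrt\tau\,\|\nabla W\|\big),\qquad\tau\ge T^{1/8}.
\end{equation}

\begin{lemma}\label{lem:linear}
Let $s\ge B$.
\begin{enumerate}[label=(\alph*)]
\item If $t\ge s+B$ and $W$ is slow, then $J^*_{t,s}[\psi_sW]=\psi_tG_{t-s}W+O(T^{-2\gamma})$.
\item If $s+\tau_0\le r\le t$, then $J^*_{t,s}=\psi_tG_{t-r}QJ^*_{r,s}+\Op(T^{-2\gamma})$.
\item For all $t\ge s$, we have $D^2S_{t,s}(u^*_s)\prec T^{1/2-2\gamma}$.
\end{enumerate}
Moreover,
\begin{equation}\label{eq:cauchy}
\|\psi^T_t(x)-\psi^{T/2}_t(x)\|_q\le T^{-\gamma/2}.
\end{equation}
\end{lemma}

\begin{proof}
To prove (a) at a point $x$, we may cut $g$ off outside the ball of radius $\Lambda^2\sqrt T$ around $x$, at negligible cost. The Fourier coefficients of $W$ then have $\ell^1$ norm $\Op(T^{7d\gamma})$, and those with $|k|>T^{-1/2+c_0}$ are negligible. Since $\gamma\ll c_0/d$, (a) follows from \eqref{eq:plane} and \eqref{eq:gauss}. The same argument with $n=2$ gives
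\begin{equation}\label{eq:slow2}
\|D^2S_{t,s}(u^*_s)[\psi_sW,\psi_sW']\|\le T^{1/2-2\gamma}\qquad\text{for slow }W,W'.
\end{equation}
For $t<s+B$ this is already contained in Lemma~\ref{lem:apriori}(c).

Next let $r'$ be the end of a good slab of length $\ell\ge2B$. We apply the last bound of \eqref{eq:H3b} to the linearized solution $J^*_{\cdot,0}\I$, which equals $z_{r'}\psi_{r'}+\Op(\eta)$ at time $r'$. This gives
\begin{equation}\label{eq:psis}
\psi_{r'}-\psi^\ell_{r'}\prec\ell^{-\gamma}.
\end{equation}
The slab $[0,T/2]$ is good outside an event of probability $T^{-M/2}$, so \eqref{eq:cauchy} follows by stationarity.

For (b), take $\ell=T^{1-5\gamma}$. Let $r_1<r_2<r_3$ be the ends of three disjoint good slabs of this length in $[s,s+\tau_0/2]$, and let $r_0=s$. Given $\|g_0\|\le1$, define
\[
W_i=Q_\ell J^*_{r_i,r_{i-1}}g_{i-1},\qquad g_i=J^*_{r_i,r_{i-1}}g_{i-1}-\psi_{r_i}W_i .
\]
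Each $W_i$ is slow. By \eqref{eq:H3b} and \eqref{eq:psis}, $g_3\prec\ell^{-3\gamma}\le T^{-2\gamma}$. For $t\ge s+\tau_0$, (a) therefore gives
\[
J^*_{t,s}g_0=\psi_tV(t)+\Op(T^{-2\gamma}),\qquad V(t)=\sum_{i=1}^3G_{t-r_i}W_i .
\]
Since $\nabla V(r)\prec\tau_0^{-1/2}$, \eqref{eq:average} shows that $QJ^*_{r,s}g_0=V(r)+\Op(T^{-2\gamma})$. This proves (b).

For (c), apply the chain rule at time $s+2\tau_0$. The first interval contributes $\Op(\sqrt{\tau_0})$. By (b), the arguments of the second derivative on the remaining interval have the form $\psi W+\Op(T^{-2\gamma})$ with $W$ slow. So \eqref{eq:slow2} applies.
\end{proof}

Let $\bar S_t$ be the flow of $\partial_tW=a_T\Delta W-f_T(W)$. By \eqref{eq:flow}, $f_T$ satisfies (F1) with a uniform constant. Formulas \eqref{eq:kato}--\eqref{eq:tree}, now without noise and mass, give for all initial data
\begin{equation}\label{eq:Sbar}
\|\bar S_t\|\le Ct^{-1/2},\qquad|D\bar S_tg|\le G_t|g|,\qquad\|D^n\bar S_t\|\le Ct^{(n-1)/2}\quad(n\le3).
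\end{equation}
Duhamel's formula on $[t/2,t]$ also gives $\|\nabla D\bar S_tg\|\le Ct^{-1/2}\|g\|$.

\begin{proposition}\label{prop:nonlinear}
Let $s=T^{1-\alpha}$, $r=s+\tau_0$ and $P=QJ^*_{r,s}$. For $t\ge r$ define
\[
\mathcal E_t(w)=S_{t,s}(u^*_s+w)-u^*_t-\psi_t\bar S_{t-r}(Pw).
\]
If $\|w\|\le T^{-1/2+\alpha}$ and $n\in\{0,1,2\}$, then $\|D^n\mathcal E_t(w)\|\le T^{(n-1)/2-\gamma/16}$.
\end{proposition}

\begin{proof}
In this proof, $\prec$ also allows factors $T^{C\alpha}$. Let $\|w\|\le2T^{-1/2+\alpha}$ and put $w(t)=S_{t,s}(u^*_s+w)-u^*_t$, so that $w(t)\prec T^{-1/2}$. Set $\tau=T^{1-\gamma}$, $\tau'=T^{1-\gamma/2}$, $t_i=r+i\tau$, and
\[
\mathcal N_i=w(t_{i+1})-J^*_{t_{i+1},t_i}w(t_i).
\]
We linearize on $[s,r]$ and on the last incomplete block by Lemma~\ref{lem:apriori}(c). This gives
\begin{equation}\label{eq:duhamel}
w(t)=J^*_{t,s}w+\sum_{t_{i+1}\le t}J^*_{t,t_{i+1}}\mathcal N_i+\Op(T^{-1/2-\gamma/2}).
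\end{equation}
Expand $\mathcal N_i$ by Taylor's formula. The quadratic term is $\Op(T^{-1/2-2\gamma})$ by Lemma~\ref{lem:linear}(c), and the quartic remainder is $\Op(\tau^{3/2}T^{-2})$. Thus
\[
\mathcal N_i=\tfrac16D^3S_{t_{i+1},t_i}(u^*_{t_i})[w(t_i),w(t_i),w(t_i)]+\Op(\tau T^{-3/2-\gamma/2}).
\]
In particular, $\mathcal N_i\prec\tau T^{-3/2}$.

Suppose that $t_i\ge s+2\tau'$. Linearizing on $[t_i-2\tau',t_i]$ and using Lemma~\ref{lem:linear}(b), we find
\[
w(t_i)=\psi_{t_i}W_i+\Op(T^{-1/2-\gamma/4}),\qquad W_i\prec T^{-1/2},\quad\nabla W_i\prec(T\tau')^{-1/2}.
\]
When we evaluate the cubic term at $x$, Lemma~\ref{lem:apriori}(c) lets us replace $W_i$ by the constant $W_i(x)$, with relative error $\Op(\sqrt{\tau/\tau'})$. Then \eqref{eq:plane} and \eqref{eq:cubic} give
\[
\mathcal N_i=-\tau\psi_{t_{i+1}}f_T(W_i)+\Op(\tau T^{-3/2-\gamma/4}).
\]
The function $T^{3/2}f_T(W_i)$ is within $T^{-\gamma}$ of a slow function. By \eqref{eq:average}, $W_i=Qw(t_i)+\Op(T^{-1/2-\gamma/4})$. For $t\ge t_{i+2}$, Lemma~\ref{lem:linear}(a) therefore yields
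\[
J^*_{t,t_{i+1}}\mathcal N_i=-\tau\psi_tG_{t-t_{i+1}}f_T(Qw(t_i))+\Op(\tau T^{-3/2-\gamma/4}).
\]
The blocks that we excluded contribute $\Op(\tau'T^{-3/2})$ to \eqref{eq:duhamel}.

Let $Y$ solve $\partial_tY=a_T\Delta Y-f_T(Qw(t_i))$ on each $[t_i,t_{i+1})$, with $Y(r)=Pw$. We use Lemma~\ref{lem:linear}(b) for the first term of \eqref{eq:duhamel}, and the bound $\|G_{h+h'}-G_h\|\le Ch'/h$ to compare the sum with an integral. The result is
\begin{equation}\label{eq:wY}
w(t)=\psi_tY(t)+\Op(T^{-1/2-\gamma/4}).
\end{equation}
The initial value of $Y$ is $\Op(T^{-1/2})$ and its source is $\Op(T^{-3/2})$. For $i\ge1$ and $t\in[t_i,t_{i+1}]$, heat kernel smoothing gives
\[
\sqrt\tau\,\|\nabla Y(t_i)\|+\|Y(t)-Y(t_i)\|\prec(Ti)^{-1/2}.
\]
By \eqref{eq:average} and \eqref{eq:wY}, $Qw(t_i)=Y(t_i)+\Op(T^{-1/2-\gamma/4})$. So $Y$ solves the effective equation up to a source $f_T(Y(t))-f_T(Qw(t_i))$, whose supremum norm has time integral $\Op(T^{-1/2-\gamma/4})$. Since $f_T$ is monotone, Kato's inequality bounds $\|Y(t)-\bar S_{t-r}(Pw)\|$ by this integral. Hence $\mathcal E_t(w)\prec T^{-1/2-\gamma/4}$.

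Finally, $D^3\mathcal E_t\prec T$ by Lemma~\ref{lem:apriori}(c) and \eqref{eq:Sbar}. Comparing derivatives with finite differences of step $h=T^{-1/2-\gamma/12}$ gives, for $n=1,2$,
\[
D^n\mathcal E_t\prec h^{-n}T^{-1/2-\gamma/4}+h^{3-n}T\le2T^{(n-1)/2-\gamma/12}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:induction}}

Steps 1 to 3 show that $\mathcal H(T/2)$ implies (H1) and (H3) at scale $T$. Note that the preceding results apply at every scale in $(T_0,T]$. We only consider masses with $|\nu|T_0\le3T_0^{-1/100}$.

\medskip\noindent\emph{Step 1: arbitrary initial data.} Let $s,r,P$ be as in Proposition~\ref{prop:nonlinear}. For every $\phi$, Lemma~\ref{lem:apriori}(b) gives $S_{s,0}\phi-u^*_s\prec T^{-1/2+\alpha/2}$, so that proposition applies. By \eqref{eq:Sbar},
\begin{equation}\label{eq:sync}
|S_{T,0}\phi-u^*_T|\le C(1+|\psi_T|)\,T^{-1/2}.
\end{equation}
Recall that $\|\psi_t\|$, $\|P\|$ and $\|J\|$ are at most $2\Lambda^{1/10}$. For $t\ge r$, the chain rule at time $s$ gives
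\[
\|D^2S_{t,0}(\phi)\|\le\Op(\sqrt s)+C\Lambda^{1/2}T^{1/2}\le\Lambda T^{1/2}.
\]
For $t\le r$ the same bound follows from Lemma~\ref{lem:apriori}(c).

On $[T-\tau_0,T]$ every solution is within $\Op(T^{-1/2})$ of $u^*$. Hence $J_{T,T-\tau_0}=J^*_{T,T-\tau_0}+\Op(T^{-2\gamma})$. Lemma~\ref{lem:linear}(b) on this interval then shows that $(1-\psi_TQ)DS_{T,0}(\phi)\prec T^{-2\gamma}$. This proves all of (H3) except the bound on $K_{T,0}$.

\medskip\noindent\emph{Step 2: a recursion for the kernel.} Fix $\phi$ and $y$, and let $j(t)=DS_{t,0}(\phi)(\cdot,y)$. Then $j(s)\prec s^{-d/2}$. By Proposition~\ref{prop:nonlinear} with $n=1$, for $t\in[T/2,T]$,
\[
j(t)=\psi_t\bar\jmath(t)+O(T^{-d/2-\gamma/17}),
\]
where $\bar\jmath$ solves the linearized effective equation. In particular $|\bar\jmath(t)|\le G_{t-T/2}|\bar\jmath(T/2)|$ and $\nabla\bar\jmath(t)\prec T^{-1/2}s^{-d/2}$. By \eqref{eq:average}, both $Q_Tj(t)$ and $Q_{T/2}j(t)$ equal $\bar\jmath(t)$ up to the same error. Define
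\[
\bar K_T=\sup_\phi|Q_TDS_{T,0}(\phi)|\le Q_TK_{T,0}.
\]
Let $E_T$ be the smallest non-negative kernel such that, for all integers $t\in(T/2,T]$,
\begin{equation}\label{eq:recursion}
\bar K_T\le G_{T/2}\bar K_{T/2}+E_T,\qquad K_{t,0}\le|\psi^T_t|\,G_{t-T/2}\bar K_{T/2}+E_T .
\end{equation}
We have shown that $E_T\le T^{-d/2-\gamma/18}$ on the event of Proposition~\ref{prop:plane}. With Lemma~\ref{lem:apriori}(a), this gives $K_{T,0}\le C\Lambda^{1/5}T^{-d/2}$ and completes (H3).

We now return to $\R^d$ and define $\bar K_T$ and $E_T$ there in the same way. We always have $E_T\le Q_TK_{T,0}+\max_tK_{t,0}$. Moreover, $\|K_{t,0}(x,0)\|_p\le C/\omega_{T/2}(x)$ for integers $1\le t\le T$, by Lemma~\ref{lem:JN}, \eqref{eq:submult} and \eqref{eq:kato}. We use this bound for $|x|>\Lambda\sqrt T$, and the torus estimate with Lemma~\ref{lem:local} elsewhere. It follows that
\begin{equation}\label{eq:E}
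\int\|E_T(x,0)\|_q\,\omega_T(x)\dd x\le T^{-\gamma/20}.
\end{equation}

\medskip\noindent\emph{Step 3: condition (H1).} For $t\le T_0$, the integrals defining $k_T$ and $k'_T$ are at most $e^{|\nu|T_0}(1+C_d\theta)$. Let $T_0<L\le T$ be a scale and let $t\in(L/2,L]$ be an integer. Iterating \eqref{eq:recursion} down to $T_0$, where we use \eqref{eq:kato}, gives
\begin{equation}\label{eq:chain}
K_{t,0}\le|\psi^L_t|\Big(e^{|\nu|T_0}p_{\vartheta(T_0,t)}+\sum_{T_0<\ell<L}p_{\vartheta(\ell,t)}E_\ell\Big)+E_L .
\end{equation}
The sum runs over scales, and the deterministic times $\vartheta$ satisfy $(t-\ell)/3\le\vartheta(\ell,t)\le3t$. By \eqref{eq:kato}, and since $z_{\sqrt{T_0}}-e^{\nu\sqrt{T_0}}\to0$ as $\beta\to0$, we also have
\begin{equation}\label{eq:psisum}
|\psi^L_t|\le1+T_0^{-1}+\sum_{T_0<\ell\le T}|\psi^\ell_t-\psi^{\ell/2}_t| .
\end{equation}

To take the maximum over $t$ we need one more estimate. Let $h_t(x)$ be either $|\psi^\ell_t-\psi^{\ell/2}_t|(x)$, or $\int E_\ell(x,y)\omega_\ell(x-y)\dd y$ with the origin of time moved to $-t$. Let $\pi_t=\omega_Tp_{\vartheta(t)}$, where $(t-t_0)/3\le\vartheta(t)\le3T$ for some integer $t_0$. We claim that
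\begin{equation}\label{eq:maximal}
\Big\|\max_{t_0<t\le T}\int\pi_th_t\Big\|_2\le C\ell^{-\gamma/40}.
\end{equation}
Indeed, $\int\pi_t\le1+C_d\theta$, and $\|h_t(x)\|_q\le\ell^{-\gamma/20}$ by \eqref{eq:cauchy} and \eqref{eq:E}. The integers with $t-t_0\le\ell^{20}$ thus contribute at most $C\ell^{20/q-\gamma/20}$. By Lemma~\ref{lem:local}, the covariance function of $h_t$ decays exponentially beyond distance $C\ell^3$, so its $L^1$ norm is at most $C\ell^{3d}$. Hence $\int\pi_th_t$ has variance at most $C\ell^{3d}(t-t_0)^{-d/2}$. The sum of these variances over $t-t_0>\ell^{20}$ is at most $C\ell^{20-7d}$, which proves \eqref{eq:maximal}.

For $k_T$, shift \eqref{eq:chain} to $[-t,0]$ and integrate in $y$. The factor $\psi^L$ is then evaluated at the origin, where \eqref{eq:psisum} and \eqref{eq:cauchy} apply. The terms with $E_\ell$ are bounded by \eqref{eq:maximal}. The maximum over $t$ of the last term is at most $L^{1/q-\gamma/20}$ in $L^q(\P)$.

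For $k'_T$, integrate \eqref{eq:chain} in $x$. The averages of $|\psi^L_t|$ are bounded by \eqref{eq:psisum} and \eqref{eq:maximal}, and the remaining integrals by \eqref{eq:E}. In both cases the Cauchy--Schwarz inequality bounds the expectation by $1+C_d\theta+CT_0^{-\gamma/40}\le1+\delta$.

\medskip\noindent\emph{Step 4: the initial scales.} Let $T\le T_0$. Condition (H1) follows from \eqref{eq:kato}. For $T\ge T_0^\kappa$, so does \eqref{eq:H3a}, with the help of \eqref{eq:down}.

As $\beta\to0$, the probability that $\|u^*_t\|\le T_0^{-10}$ on the torus for all $t\le T$ tends to one, and $\psi^T_T\to\I$ in probability. On that event, every solution obeys $\|u_t\|\le Ct^{-1/2}$. Duhamel's formula then gives $\|D^2S_{t,0}\|\le C\sqrt t$ and $\|\nabla DS_{T,0}\|\le CT^{-1/2}$. The latter implies $\|(1-Q_T)DS_{T,0}\|\le CT^{-4\gamma}$. This proves \eqref{eq:H3b}.

For $\beta=0$ we have $z_t=e^{\nu t}$, $a_T=1$, $\mu_T=\nu T/2$ and $f_T=(1+O(\nu T))f$. These are the limits of the same quantities as $\beta\to0$, uniformly in $\nu$. So for small $\beta$, the triples $(z_t,a_T,f_T)$ are within $CT_0^{-1/100}$ of $(1,1,f)$ up to scale $T_0$. The increments in \eqref{eq:flow} add up to $O(T_0^{-c_0})$. Hence (H2) holds initially and is preserved by the induction.

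\medskip\noindent\emph{Step 5: tuning the mass.} We construct nested closed intervals $I_T$ of masses such that $\mathcal H(T)$ holds on $I_T$ and $\mu_T$ maps $I_T$ onto $[-T^{-1/100},T^{-1/100}]$. The function $\mu_T$ is continuous in $\nu$, so Step 4 provides $I_{T_0}$. Given $I_{T/2}$, conditions (H1)--(H3) hold on it at scale $T$. By \eqref{eq:flow}, $\mu_T$ takes values above $T^{-1/100}$ and below $-T^{-1/100}$ on $I_{T/2}$. The intermediate value theorem provides $I_T$. We take for $\nu_c$ any point of $\bigcap_TI_T$.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

From now on $\nu=\nu_c$. Estimates on tori are transferred to $\R^d$ by Lemma~\ref{lem:local}. By \eqref{eq:flow}, $(z_T,a_T,f_T)$ converges at rate $T^{-c_0}$ to a limit $(z,a,\bar f)$, with $z,a\ge1/2$ and $\bar f\in\mathcal U$. We now write $G_t=e^{ta\Delta}$.

\subsection{The stationary solution and the relaxation}

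\begin{proof}[Existence, uniqueness and item (i)]
By \eqref{eq:cauchy}, $\|\psi^T_T(x)\|_2$ is bounded uniformly in $T$. We combine \eqref{eq:sync} with \eqref{eq:down} on the exceptional event. When $t-s$ is a scale larger than $T_0$, this gives
\begin{equation}\label{eq:diam}
\E\sup_{\phi,\phi'}|S_{t,s}\phi(x)-S_{t,s}\phi'(x)|^2\le C/(t-s).
\end{equation}
By the flow property, the supremum decreases as $s$ decreases. Together with \eqref{eq:down} for $t-s\le2T_0$, this proves \eqref{eq:diam} for all $s<t$.

Almost surely, the supremum therefore tends to zero as $s\to-\infty$, for all integers $t$ and almost all $x$. By \eqref{eq:kato}, \eqref{eq:down} and dominated convergence, it does so locally uniformly in $(t,x)$. Hence $u(t)=\lim_{s\to-\infty}S_{t,s}0$ exists and solves the equation. It has polynomial growth by \eqref{eq:down}, and every solution defined on all of $\R$ coincides with it. It is stationary by construction, and (i) follows from \eqref{eq:diam}.
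\end{proof}

\begin{proof}[Proof of (ii)]
Choose the scale $T$ such that $t'=\eps^{-2}t\in(T/2,T]$. Let $s,r,P$ be as in Proposition~\ref{prop:nonlinear}. Put $g=\eps\phi(\eps\,\cdot)$ and $w=S_{s,0}g-u^*_s$. By Lemma~\ref{lem:apriori}(c), $w=J^*_{s,0}g+\Op(\sqrt s/T)$. The function $g$ varies by $\Op(\sqrt r/T)$ over the range of $QJ^*_{r,0}$. So \eqref{eq:conc} gives $Pw=z_rg+o(\eps)$. Proposition~\ref{prop:nonlinear} now shows that, with probability tending to one,
\[
S_{t',0}g=u^*_{t'}+\psi^T_{t'}\,\bar S_{t'-r}(z_rg)+o(\eps).
\]
After rescaling and testing, \eqref{eq:average} allows us to replace $\psi^T$ by $\I$. The effective equation is scale invariant and its coefficients converge, so the second term converges to $U(t)$. The first term is centered. By \eqref{eq:malliavin} and Lemma~\ref{lem:apriori}(a), its variance after rescaling and testing is $\Op(\eps^{d-4})$.
\end{proof}

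\subsection{The Gaussian limit}

Let $J$ be the linearized flow along the stationary solution $u$, and let $j(t)=J_{t,0}\rho_0$. For a random field $g$ put $[g]=\int\|g(x)\|_q\dd x$. By Lemma~\ref{lem:apriori},
\begin{equation}\label{eq:jbounds}
\sup_x\|j(t,x)\|_q\le C(1+t)^{-d/2+C\kappa},\qquad\big[\,|x|^lj(t)\big]\le C(1+t)^{l/2+C\kappa}\quad(l=0,1).
\end{equation}
The same bounds hold along every $S_{\cdot,s}0$ with $s\le0$. Since the Malliavin derivative is closed, $\mathcal D_{s,y}u_t=\beta J_{t,s}\rho_y$.

\begin{lemma}\label{lem:llt}
The limit $m=\lim_{t\to\infty}\int j(t,x)\dd x$ exists in $L^q(\P)$, and $\E m\ne0$. With $\hat\jmath(t)=p_{t^{3/4}}*j(t)$, we have
\[
[\hat\jmath(t)-m\,p_{at}]\le C(1+t)^{-\gamma/6}.
\]
\end{lemma}

\begin{proof}
Let $T_0\le\tau\le t\le2\tau$. Take a scale $T$ comparable to $\tau^{1+\gamma}$, and apply Section~\ref{sec:induction} on the time interval $[-T/2,T/2]$. On $[0,2\tau]$, the solution $u$ is within $\Op(T^{-1/2})$ of the reference solution. Their linearized flows therefore differ there by $\Op(\tau^{-\gamma/2})$. We apply Lemma~\ref{lem:linear}(b) with initial time $\tau/2$ and intermediate time $3\tau/4$, and then \eqref{eq:average}. This gives a field $V\prec\tau^{-d/2}$ such that
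\[
\hat\jmath(t')=G_{t'-3\tau/4}V+\Op(\tau^{-d/2-\gamma/2}),\qquad t'\in\{\tau,t\}.
\]
The contribution of $|x|>\Lambda^2\sqrt\tau$ is negligible, as in the proof of \eqref{eq:E}. Hence
\begin{equation}\label{eq:step}
[\hat\jmath(t)-G_{t-\tau}\hat\jmath(\tau)]\le\tau^{-\gamma/3}.
\end{equation}
Thus $m_\tau=\int j(\tau)$ converges, and $\|m-m_\tau\|_q\le C\tau^{-\gamma/3}$ with $C$ independent of $T_0$. For large $t$, sum \eqref{eq:step} over dyadic times between $\tau\asymp\sqrt t$ and $t$. By \eqref{eq:jbounds}, $[G_{t-\tau}\hat\jmath(\tau)-m_\tau p_{at}]\le Ct^{-1/5}$. The stated bound follows.

Finally, \eqref{eq:diam} gives $\E|u(0,0)|^2\le2\E|S_{L,0}0(0)|^2+C/L$ for every $L$. So $\E|u(0,0)|^2\to0$ as $\beta\to0$. By Duhamel's formula, $\E m_{T_0}-e^{\nu T_0}\I\to0$. Therefore $|\E m-\I|\le1/2$ for small $\beta$.
\end{proof}

\begin{proof}[Proof of the convergence]
Let $m(s,y)$ be the translate of $m$ to the point $(s,y)$, and put $\bar m(s,y)=\E[m(s,y)\mid\mathcal F_s]$. Fix a Schwartz function $\varphi$ and let $\varphi_\eps=\varphi(\eps\,\cdot)$. Since $u$ is centered, the Clark--Ocone formula gives
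\[
\langle u_\eps(t),\varphi\rangle=\beta\eps^{1+d/2}\int_{-\infty}^{\eps^{-2}t}\!\!\int\E[\Phi(s,y)\mid\mathcal F_s]\,\xi(\mathrm ds\,\mathrm dy),\qquad\Phi(s,y)=\int\varphi_\eps\,J_{\eps^{-2}t,s}\rho_y .
\]
Put $\tau=\eps^{-2}t-s$ and $\Theta(\tau)=\int\|\Phi(s,y)-m(s,y)G_\tau\varphi_\eps(y)\|_q^2\dd y$. Young's inequality, Lemma~\ref{lem:llt} and \eqref{eq:jbounds} give the two bounds
\[
\Theta(\tau)\le C\eps^{-d}\big((1+\tau)^{-\gamma/3}+\eps^4(1+\tau)^{3/2+C\kappa}\big),\qquad\Theta(\tau)\le C\eps^{-2d}\tau^{-d/2+C\kappa}\quad(\tau\ge1).
\]
The term with $\eps^4$ accounts for replacing $\varphi_\eps$ by $p_{\tau^{3/4}}*\varphi_\eps$. We use the first bound for $\tau\le\eps^{-2-\gamma/3}$ and the second for larger $\tau$. Then $\eps^{2+d}\int_0^\infty\Theta\le C\eps^{\gamma/3}$. The Burkholder--Davis--Gundy and Minkowski inequalities yield
\begin{equation}\label{eq:approx}
\|\langle u_\eps(t),\varphi\rangle-Y_\eps(t,\varphi)\|_q\le C\eps^{\gamma/6},
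\end{equation}
where, with $\xi_\eps$ the rescaled white noise,
\[
Y_\eps(t,\varphi)=\beta\int_{-\infty}^t\!\int G_{t-s}\varphi(y)\,\bar m(\eps^{-2}s,\eps^{-1}y)\,\xi_\eps(\mathrm ds\,\mathrm dy).
\]

The field $\bar m\bar m^{\mathsf T}$ is a stationary function of the white noise, hence ergodic. Its mean commutes with $\Gamma$. By (F2), $\beta^2\E[\bar m\bar m^{\mathsf T}]=\sigma^2\I$, and $\sigma>0$ since $\E\bar m\neq0$. The function $(s,y)\mapsto G_s\varphi(y)$ is square integrable on $\R_+\times\R^d$. By the mean ergodic theorem, the joint brackets of the integrals $Y_\eps(t_i,\varphi_i)$ converge in $L^1(\P)$ to the covariances of the $\langle X(t_i),\varphi_i\rangle$. The martingale central limit theorem \cite[Theorem 7.1.4]{EK} gives convergence of the finite-dimensional distributions.

For tightness, let $h=|t-t'|\le1$. We have $\|Y_\eps(t,\varphi)-Y_\eps(t',\varphi)\|_q\le Ch^{1/2}$. Directly from the equation, $\|\langle u_\eps(t)-u_\eps(t'),\varphi\rangle\|_q\le C\eps^{-d}h^{1/2}$. We use the second bound for $h\le\eps^{4d}$, and the first together with \eqref{eq:approx} otherwise. This gives
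\[
\|\langle u_\eps(t)-u_\eps(t'),\varphi\rangle\|_q\le Ch^{\gamma/(24d)} .
\]
Since $q>24d/\gamma$, Kolmogorov's criterion shows that $\langle u_\eps,\varphi\rangle$ is tight for every $\varphi$. By Mitoma's theorem \cite{Mit}, $u_\eps$ is tight in $C(\R,\mathcal S'(\R^d)^N)$.
\end{proof}

\appendix
\section{Pathwise preliminaries}\label{app}

\begin{lemma}\label{lem:wp}
Almost surely, on $\R^d$ or on a torus, \eqref{eq:main} has a unique global solution for every initial time and every initial condition. The flow is smooth in bounded directions and satisfies \eqref{eq:kato}--\eqref{eq:tree}. The supremum of $|S_{t,0}0(x)|$ over $t\le3$ and $|x|\le1$ has moments of all orders, uniformly in $\beta\le1$ and in the side of the torus.
\end{lemma}

\begin{proof}
Let $Z$ solve the equation with $f=0$ and zero initial condition. This Gaussian field is smooth in $x$ and grows more slowly than any power. The function $v=u-Z$ solves $\partial_tv=\Delta v+\nu v-f(v+Z)$. Since $f$ is monotone, Kato's inequality gives
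\[
\partial_t|v|\le\Delta|v|+\nu|v|+|f(Z)| .
\]
For truncated data and noise, local solutions are therefore global. This bound and interior parabolic estimates allow us to remove the truncation. The moment bound follows as well.

The difference $w$ of two solutions satisfies $\partial_t|w|\le\Delta|w|+\nu|w|-c|w|^3$, which gives uniqueness. Comparison with the supersolution $c^{-1/2}(|\nu|+1/(2(t-s)))^{1/2}$ gives \eqref{eq:down}. The symmetric part of $Df(u)$ is non-negative, so the Feynman--Kac formula gives \eqref{eq:kato}. Differentiating the equation gives \eqref{eq:tree} and its analogues.
\end{proof}

On a torus and a bounded time interval, the same argument shows that the solution is a smooth function of $(\phi,Z,\nu)$, with derivatives of polynomial growth. With the next lemma, this justifies the Malliavin derivatives and the continuity in $\nu$ and $\beta$ used above. It also lets us restrict suprema over $\phi$ to a countable set.

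\begin{lemma}\label{lem:local}
Let $T$ be large and $L\ge T^3$. Consider two copies of \eqref{eq:main}, each on $\R^d$ or on a torus of side at least $L$. Suppose that their noises, their initial data, and directions $g_1,\dots,g_4$ bounded by one agree on $[-L/3,L/3]^d$. Then, for $t\le T$ and $x,y\in[-L/4,L/4]^d$, the quantities
\[
S_{t,0}\phi(x),\qquad DS_{t,0}(\phi)(x,y),\qquad D^nS_{t,0}(\phi)[g_1,\dots,g_n](x)\quad(n\le4)
\]
differ between the two copies by at most $e^{-L}A$. The random variable $A$ does not depend on the data or the directions, and each of its moments is bounded uniformly in $L$ and $T$.
\end{lemma}

\begin{proof}
By \eqref{eq:down} and Lemma~\ref{lem:wp}, both solutions are bounded on the larger cube by $Ct^{-1/2}+LA$, whatever their data. By \eqref{eq:kato} and the tree formula, the fields $D^nS[g_1,\dots,g_n]$ are bounded there by $e^{CT}L^CA$.

The modulus of the difference of the two solutions is a subsolution of $\partial_t-\Delta-\nu$ in that cube, with zero initial value. For a Brownian motion started at distance $cL$ from the boundary, the density of the exit time is at most $Ce^{-c'L^2/T}$ on $[0,T]$. On a slightly smaller cube, the difference is therefore at most $e^{CT-c'L^2/T}L^CA$.

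The difference of two derivatives of order $n$ obeys the same inequality with a source. This source is controlled by the differences of lower order, multiplied by the bounds above. We repeat the argument on successively smaller cubes. Since $L^2/T\ge L^{5/3}$, the claim follows.
\end{proof}

\end{document}
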